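\documentclass[a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\def\hf{\mathcal{F}}
\def\hg{\mathcal{G}}
\def\hh{\mathcal{H}}
\def\he{\mathcal{E}}
\def\hl{\mathcal{L}}
\def\hz{\mathcal{Z}}
\def\hu{\mathcal{U}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}

\begin{document}

\title{\bf\Large The Erd\H{o}s Matching Conjecture and its Hilton--Milner version for $n\geq (s+1)(k+C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathcal{F}\subset\binom{[n]}{k}$ be a $k$-graph with no $s+1$ pairwise disjoint edges. We prove that there is an absolute constant $C$ such that for all $k\geq 2$, $s\geq C$ and $n\geq (s+1)(k+C)$, either some $s$ vertices meet every edge, or $|\mathcal{F}|\leq\binom{n}{k}-\binom{n-s}{k}-\binom{n-s-k}{k-1}+1$. This confirms the Erd\H{o}s Matching Conjecture and the stability conjecture of Frankl and Kupavskii in this range. The bound is attained, and the condition on $n$ is optimal apart from the value of $C$. Unless $s$ is large in terms of $k$, the two conjectures were known for $n\geq\frac53sk-\frac23s$ and for $n\geq(2+o(1))sk$, respectively.

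\vspace{6pt}
{\noindent\bf AMS classification:} 05D05.

\vspace{6pt}
{\noindent\bf Key words:} Matching number; covering number; shifting; Erd\H{o}s Matching Conjecture.
\end{abstract}

\section{Introduction}

For integers $a\leq b$ put $[a,b]=\{a,\ldots,b\}$ and $[n]=[1,n]$, and write $\binom{X}{k}$ for the family of $k$-subsets of $X$. A family $\hf\subset\binom{[n]}{k}$ is a {\it $k$-graph} and its members are {\it edges}. The {\it matching number} $\nu(\hf)$ is the largest number of pairwise disjoint edges. A set meeting all edges is a {\it cover}, and the {\it covering number} $\tau(\hf)$ is the least size of a cover. For $n\geq(s+1)k$ there are two obvious $k$-graphs with matching number $s$, the clique on $(s+1)k-1$ vertices and
\[
\he(n,k,s)=\left\{F\in\binom{[n]}{k}\colon F\cap[s]\neq\emptyset\right\}.
\]

\begin{conj}[Erd\H{o}s Matching Conjecture \cite{E65}]\label{conj-emc}
If $n\geq(s+1)k$, $\hf\subset\binom{[n]}{k}$ and $\nu(\hf)\leq s$, then
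\[
|\hf|\leq\max\left\{\binom{n}{k}-\binom{n-s}{k},\ \binom{(s+1)k-1}{k}\right\}.
\]
\end{conj}

The case $s=1$ is the Erd\H{o}s--Ko--Rado Theorem \cite{EKR}. For $k=2,3,4$ see \cite{EG}, \cite{F17} and \cite{HHL}. The best ranges that hold for all $k$ at once are due to Frankl and to Frankl and Kupavskii.

\begin{thm}[\cite{F13,FK22}]\label{thm-fk}
Let $\hf\subset\binom{[n]}{k}$ and $\nu(\hf)\leq s$. Then $|\hf|\leq|\he(n,k,s)|$ if $n\geq(2s+1)k-s$, and also if $n\geq\frac53sk-\frac23s$ and $s$ exceeds an absolute constant.
\end{thm}

For fixed $k$ and $s\geq s_0(k)$ much more is now known. Cao, Liu and Zhang \cite{CLZ} obtained the range $n\geq(k+1)s$, and Chi, Sun and Wang \cite{CSW} proved the conjecture. These papers use the connection with tail inequalities for sums of independent random variables, which was developed in \cite{AFHRRS}. They do not apply when $k$ is large compared with $s$. (A proof of the whole conjecture was announced in \cite{M26}, but the later papers just quoted treat it as open.)

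It is natural to ask what happens when the subfamilies of $\he(n,k,s)$ and their isomorphic copies are excluded, that is, when $\tau(\hf)>s$. For $s=1$ the answer is classical.

\begin{thm}[Hilton--Milner Theorem \cite{HM}]\label{thm-hm}
If $n>2k\geq4$, $\hf\subset\binom{[n]}{k}$ and $\nu(\hf)=1<\tau(\hf)$, then $|\hf|\leq\binom{n-1}{k-1}-\binom{n-k-1}{k-1}+1$.
\end{thm}

\begin{example}
With $E=[s+1,s+k]$ define
\[
\hh(n,k,s)=\he(n,k,s-1)\cup\left\{F\in\binom{[n]}{k}\colon s\in F,\ F\cap E\neq\emptyset\right\}\cup\{E\}.
\]
\end{example}

For $n\geq(s+1)k$ this family has matching number $s$ and covering number $s+1$. Bollob\'as, Daykin and Erd\H{o}s \cite{BDE} showed that it is a largest $k$-graph with $\nu\leq s<\tau$ when $n>2k^3s$. Frankl and Kupavskii \cite{FK19} lowered this to $n\geq(2+o(1))sk$, where $o(1)$ refers to $s\to\infty$. They conjectured that for every $n$ the maximum is attained by $\hh(n,k,s)$ or by one of the families $\{F\colon|F\cap[(s+1)i-1]|\geq i\}$, $2\leq i\leq k$. For $s\geq s_0(k)$ a theorem of this type is given in \cite[Section 9.2]{CSW}.

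Our main result proves both conjectures in a range whose constants do not depend on $k$.

\begin{thm}\label{thm-main}
There is an absolute constant $C$ with the following property. Let $k\geq2$, $s\geq C$ and $n\geq(s+1)(k+C)$. If $\hf\subset\binom{[n]}{k}$ satisfies $\nu(\hf)\leq s<\tau(\hf)$, then
\begin{align}\label{ineq-main}
|\hf|\leq|\hh(n,k,s)|=\binom{n}{k}-\binom{n-s}{k}-\binom{n-s-k}{k-1}+1.
\end{align}
\end{thm}

\begin{cor}\label{cor-emc}
For $n,k,s$ as in Theorem \ref{thm-main}, every $\hf\subset\binom{[n]}{k}$ with $\nu(\hf)\leq s$ satisfies $|\hf|\leq\binom{n}{k}-\binom{n-s}{k}$. Equality holds only if $\hf$ is isomorphic to $\he(n,k,s)$.
\end{cor}

The condition on $n$ is optimal up to the value of $C$. Indeed, let $s\geq20$ and $(s+1)k\leq n\leq(s+1)(k+\frac15)$. Then the clique contains more than $\frac34$ of all $k$-sets, while $\he(n,k,s)$ contains a proportion of at most $1-(1-\frac1k)^k\leq\frac34$.

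We do not prove the two conjectures in full. The case $s<C$ is not treated, and for each $k$ and $s\geq C$ at most $C(s+1)$ values of $n$ remain. Theorem \ref{thm-fk} leaves about $\frac23sk$ values. For the product measure $\mu_p(\hf)=\sum_{F\in\hf}p^{|F|}(1-p)^{n-|F|}$ and $s\geq C$ no gap remains.

\begin{cor}
Let $s\geq C$ and $0<p\leq\frac1{s+1}$. If $\hf$ is a family of non-empty subsets of $[n]$ with $\nu(\hf)\leq s$, then $\mu_p(\hf)\leq1-(1-p)^s$.
\end{cor}

\begin{proof}
For $p<\frac1{s+1}$ apply Corollary \ref{cor-emc} to $\{A\in\binom{[N]}{\lfloor pN\rfloor}\colon A\cap[n]\in\hf\}$ and let $N\to\infty$. The case $p=\frac1{s+1}$ follows by continuity.
\end{proof}

For $p>\frac1{s+1}$ the sets of size greater than $\frac{n}{s+1}$ show that no bound below $1$ holds.

The condition $\tau(\hf)>s$ may be destroyed by shifting. We handle it by {\it shifting ad extremis}, the method that Frankl and Wang \cite{FW} used for intersecting families with covering number three. Write $A\prec B$ for two $k$-sets if, for every $i$, the $i$th smallest element of $A$ is at most that of $B$. A $k$-graph is {\it initial} if it is closed downwards under $\prec$. In Section 2 we reduce Theorem \ref{thm-main} to initial families. For these we prove the following approximate statement, where $\hf(\overline{S})=\{F\in\hf\colon F\cap S=\emptyset\}$.

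\begin{prop}\label{prop-stab}
For every $0<\delta\leq1$ there is a $C_0$ such that the following holds for $k\geq1$, $s\geq C_0$ and $n\geq(s+1)(k+C_0)$. Let $\hf\subset\binom{[n]}{k}$ be initial with $\nu(\hf)\leq s$. Then
\begin{itemize}
\item[(i)] $|\hf|<\frac34\binom nk$;
\item[(ii)] if $|\hf|\geq|\he(n,k,s-1)|$, then $|\hf(\overline{[s]})|\leq\delta s\binom{n-s}{k-1}$.
\end{itemize}
\end{prop}

The main difficulty is that for $k$ much larger than $s$ we must find a matching that misses only $O(s)$ vertices. We encode an edge by its first few elements together with a Gaussian vector, and fit the vectors together by Ehrhard's inequality, which does not depend on the dimension. What is left is an inequality for Poisson sums. It is proved in Section 3, and Proposition \ref{prop-stab} follows in Section 4. Section 5 deduces the exact bound.

We close the introduction with the results that we quote. For $k\leq h\leq n$ let $\hf^{(h)}$ be the family of $h$-subsets of $[n]$ that contain an edge of $\hf$.

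\begin{thm}[Kruskal--Katona \cite{Kr,Ka}]\label{thm-kk}
If $\hf\subset\binom{[n]}{k}$ and $|\hf|\geq|\he(n,k,y)|$, then $|\hf^{(h)}|\geq|\he(n,h,y)|\geq(1-e^{-yh/n})\binom nh$.
\end{thm}

\begin{thm}[Vlassis--Thomas \cite{VT}]\label{thm-vt}
Let $E_0,\ldots,E_m$ be independent exponential variables of mean $1$. For $x\in[0,\infty)^m$ put $K(x)=\PP(\sum_{i=1}^mx_iE_i\leq\sum_{i=0}^mE_i)$. If $\xi_1,\ldots,\xi_m$ are independent non-negative random variables with means at most $1$, then $\PP(K(\xi_1,\ldots,\xi_m)\leq\alpha)\leq\alpha$ for all $0\leq\alpha\leq1$.
\end{thm}

Let $\gamma$ be the standard Gaussian measure on $\mathbb{R}^d$ and $\Phi$ the standard normal distribution function.

\begin{thm}[Borell's form of Ehrhard's inequality \cite{B08}]\label{thm-borell}
If $G,G'\subset\mathbb{R}^d$ are closed, $\gamma(G)\geq\Phi(a)$ and $\gamma(G')\geq\Phi(a')$ for reals $a,a'$, then $\gamma(G+G')\geq\Phi(a+a')$.
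\end{thm}

\begin{thm}[Sakhanenko \cite{S85}]\label{thm-sakh}
Independent centred random variables $\xi_1,\ldots,\xi_\ell$ can be coupled with independent centred Gaussian variables $\xi'_1,\ldots,\xi'_\ell$ of the same variances so that $\EE\max_j|\sum_{i\leq j}(\xi_i-\xi_i')|^3\leq K\sum_i\EE|\xi_i|^3$, where $K$ is an absolute constant.
\end{thm}

\section{Shifting ad extremis and initial families}

In this section we reduce the problem to initial families and record two of their properties.

For $i<j$ the {\it shift} $S_{ij}$ replaces each $F\in\hf$ with $j\in F$, $i\notin F$ by $(F\setminus\{j\})\cup\{i\}$, unless that set is already an edge. It preserves $|\hf|$ and does not increase $\nu(\hf)$, and a family fixed by all shifts is initial (see \cite{F87}).

\begin{defn}[cf.\ \cite{FW}]
A family $\hf$ with $\tau(\hf)>s$ is {\it shifted ad extremis} if for all $i<j$ either $S_{ij}(\hf)=\hf$ or $\tau(S_{ij}(\hf))\leq s$. A pair of the second kind is {\it shift-resistant}.
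\end{defn}

Each shift that changes $\hf$ decreases $\sum_{F\in\hf}\sum_{x\in F}x$. So by applying shifts that keep $\tau>s$ we reach a family that is shifted ad extremis. As in \cite{FW}, a shift-resistant pair produces a small cover. The rest of the next proof follows the argument of Frankl and F\"uredi \cite{FF} for $s=1$; see also \cite{FK19}.

\begin{lem}\label{lem-reduce}
Let $k\geq2$, $n\geq(s+1)k$, $\hf\subset\binom{[n]}{k}$ and $\nu(\hf)\leq s<\tau(\hf)$. Then there is an initial $\hf'\subset\binom{[n]}{k}$ with $|\hf'|\geq|\hf|$ and $\nu(\hf')\leq s<\tau(\hf')$.
\end{lem}

\begin{proof}
We may assume that $\hf$ is shifted ad extremis and not initial. Take a shift-resistant pair $(i,j)$ and a cover $T_0$ of $S_{ij}(\hf)$ with $|T_0|\leq s$. Since $T_0$ does not cover $\hf$, it meets $\{i,j\}$. Hence $T=T_0\cup\{i,j\}$ is a cover of $\hf$ of size exactly $s+1$. Relabel the vertices so that $T=[s+1]$. As $T$ is a minimum cover, for each $v\in T$ some edge meets $T$ in $v$ only.

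Add to $\hf$ all $k$-sets with at least two elements in $T$. Among $s+1$ disjoint edges each would meet $T$ exactly once, so $\nu\leq s$ still holds. Now apply the shifts $S_{xy}$ with $s+1<x<y$ until they all fix the family. Intersections with $T$ do not change, so the resulting family contains $\{v\}\cup[s+2,s+k]$ for every $v\in T$. Together with the added sets this gives all of $\binom{[s+k]}{k}$. This clique has covering number $s+1$ and is preserved by every shift. Thus we can continue shifting until the family is initial.
\end{proof}

The following criterion is folklore.

\begin{lem}\label{lem-hall}
Let $\hf$ be initial and $A_1,\ldots,A_t\in\hf$, not necessarily distinct. If $\sum_i|A_i\cap[x]|\leq x$ for all $x$, then $\nu(\hf)\geq t$.
\end{lem}

\begin{proof}
List the elements of all the $A_i$, with multiplicity, in non-decreasing order. By assumption the $j$th term is at least $j$. Replacing it by $j$, for every $j$, gives pairwise disjoint sets $A_i'\prec A_i$.
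\end{proof}

For an $\ell$-graph $\hg$ and a set $X$, the {\it density of $\hg$ on $X$} is
\[
\varrho(\hg,X)=\left|\hg\cap\binom X\ell\right|\bigg/\binom{|X|}{\ell}.
\]
If $\hg$ is initial, then the degrees in $\hg\cap\binom X\ell$ are non-increasing along $X$. In particular,
\begin{align}\label{ineq-mono}
\varrho(\hg,[a+1,b])\leq\varrho(\hg,[a,b])\leq\varrho(\hg,[a,b-1]).
\end{align}

\section{An inequality for Poisson sums}

In this section $T_1<T_2<\cdots$ are the points of a Poisson process $\Pi$ of intensity $1$ on $(0,\infty)$, and $Z$ is an independent standard normal variable. A {\it weight} is a non-increasing function $w\colon(0,\infty)\to[0,\infty)$ with bounded support and finitely many values.

\begin{prop}\label{prop-poisson}
For every $0<\delta\leq 1$ there is a $\delta'>0$ with the following property. Let $w$ be a weight and $\sigma\geq0$, not both zero, and put $X=\sum_iw(T_i)-\int w+\sigma Z$. If $\PP(X\geq0,\ T_1>1)\geq\delta$, then $\PP(X\geq0)\leq1-\frac1e-\delta'$.
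\end{prop}

The bound $1-\frac1e$ is the Poisson case of Feige's conjecture. It was proved in \cite{Fu,NW} by combining Theorem \ref{thm-vt} with Gr\"unbaum's inequality. We use the same two ingredients and obtain the gain $\delta'$ by perturbing $w$. Below, $E_0,E_1,\ldots$ are independent exponential variables of mean $1$, independent of $\Pi$.

\begin{lem}\label{lem-vt}
For a non-zero weight $w$ let $\kappa=\PP(\sum_iw(T_i)E_i\leq\int w\mid\Pi)$. Then $\PP(\kappa\leq\alpha)\leq\alpha$ for all $0\leq\alpha\leq1$.
\end{lem}

\begin{proof}
Normalize so that $\int w=1$. Colour the points independently and uniformly with $m$ colours, and let $\xi_j$ be $m$ times the total weight of colour $j$. The $\xi_j$ are independent with mean $1$. With probability tending to $1$ as $m\to\infty$, the points of positive weight get distinct colours. In that case
\[
K(\xi_1,\ldots,\xi_m)=\PP\Big(\sum_iw(T_i)E_i\leq\frac{E_0+\cdots+E_m}{m}\ \Big|\ \Pi\Big).
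\]
Given $\Pi$, the sum on the left has no atom at $1$. Hence $K(\xi_1,\ldots,\xi_m)\to\kappa$ in probability, and Theorem \ref{thm-vt} gives the lemma.
\end{proof}

\begin{lem}\label{lem-grun}
There is an absolute constant $c>0$ with the following property. Let $y_1\geq y_2\geq\cdots\geq0$ be a finite non-zero sequence with Euclidean norm $\|y\|$. Put $Y=\sum_iy_i(E_i-1)$ and $q=1-y_1^2/\|y\|^2$. Then for $x\geq0$,
\begin{align}
\PP(Y>-x)&\geq e^{-1}+c\min\{1,x/\|y\|\},\label{ineq-g1}\\
\PP(Y>x)&\geq e^{-1}+cq-x/\|y\|.\label{ineq-g2}
\end{align}
\end{lem}

\begin{proof}
Assume $\|y\|=1$. Then $Y$ has a log-concave density, mean $0$ and variance $1$. So $G(x)=-\log\PP(Y>x)$ is convex, and $G(Y)$ is exponential with mean $1$. Let $\ell(x)=G(0)+ax$ be a supporting line of $G$ at $0$ and put
\[
\Delta=\EE|G(Y)-\ell(Y)|=1-G(0).
\]
Thus $G(0)\leq1$, and Chebyshev's inequality gives $G(-2)\leq\log\frac43<\frac13$. By convexity $G(-x)\leq1-x/3$ for $0\leq x\leq2$, which implies \eqref{ineq-g1}.

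A log-concave density of variance $1$ is at most $1$ (see \cite[Lemma 5.5]{LV}), and $\PP(Y>0)=e^{\Delta-1}$. Hence for \eqref{ineq-g2} it suffices to show $q=O(\Delta)$, and we may assume that $\Delta$ is small. Put $z_i=a^2y_i^2$. Comparing the moduli of the characteristic functions of $G(Y)$ and $\ell(Y)$ gives
\[
\Big|(1+\theta^2)^{-1/2}-\prod_i(1+\theta^2z_i)^{-1/2}\Big|\leq\theta\Delta\qquad(\theta>0).
\]
Let $e_j$ be the elementary symmetric polynomials of the $z_i$. Taking $\theta^2=1$ and $\theta^2=2$ we get $\sum_{j\geq1}e_j=1+O(\Delta)$ and $\sum_{j\geq1}2^je_j=2+O(\Delta)$. Therefore $\sum_{j\geq2}e_j=O(\Delta)$ and $e_1=1+O(\Delta)$. Since $2e_2\geq e_1^2-z_1e_1=qe_1^2$, we obtain $q=O(\Delta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-poisson}]
If $\sigma>0$, extend $w$ by the value $\sigma/\sqrt R$ on an interval of length $R$ following its support, and drop the term $\sigma Z$. For large $R$ this is a weight. As $R\to\infty$ both probabilities converge to the original ones, by the central limit theorem and because $X$ has no atoms. So, after halving $\delta$, we may assume $\sigma=0$.

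For $I\subset(0,\infty)$ put $X_I=\sum_{T_i\in I}w(T_i)-\int_Iw$ and $V_I=\sum_{T_i\in I}w(T_i)^2$. Let $U=(1,\infty)$ and $W=\int_0^1w>0$. If $X\geq0$ and $T_1>1$, then $X_U\geq W$. Hence $w$ does not vanish identically on $U$, and we normalize so that $\int_Uw^2=1$. Chebyshev's inequality gives $W\leq\delta^{-1/2}$. Consequently $w(x)\leq M:=2\delta^{-1/2}$ for $x\geq\frac12$.

Put $a=1/(4M^2)$ and $u=1-a$, and let $\zeta>0$ be sufficiently small in terms of $\delta$. Consider the events
\[
B_1=\Big\{X\geq0,\ T_1>u,\ \sum_{i\geq2}w(T_i)^2<\zeta^2\Big\},\qquad B_2=\{X_U<-1/\zeta\}\cup\{V_U>1/\zeta^2\}.
\]

\begin{claim}\label{claim-bad}
$\PP(B_1\cup B_2)\leq20\exp(-1/(64M^2\zeta^2))$.
\end{claim}

\begin{proof}
We use Markov's inequality and the formula $\EE\exp(\sum_if(T_i))=\exp\int(e^f-1)$. It gives $\EE e^{-\theta X_U}\leq e^{\theta^2/2}$ for $\theta>0$ and $\EE e^{V_U/M^2}\leq e$. Thus $\PP(B_2)\leq e^{-1/(2\zeta^2)}+e^{1-1/(M\zeta)^2}$.

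Let $I=\{x\in U\colon w(x)\leq\zeta\}$. On $B_1$ we have $V_I\leq2\zeta^2$. If $\int_Iw^2\geq\frac12$, then $\EE e^{-V_I/\zeta^2}\leq e^{-1/(4\zeta^2)}$, so $\PP(B_1)\leq e^{2-1/(4\zeta^2)}$.

Otherwise $\int_{U\setminus I}w\geq\frac1{2M}$, and $w>\zeta$ everywhere outside $I$. On $B_1$ only $T_1$ can lie outside $I$, whence
\[
X-X_I\leq w(u)-uw(u)-\frac1{2M}\leq-\frac1{4M}.
\]
Thus $X_I\geq\frac1{4M}$ on $B_1$. Since $e^{x-x^2/2}\leq1+x$ for $x\geq0$, we have $\EE\exp(\theta X_I-\theta^2V_I/2)\leq1$ for $\theta>0$. The choice $\theta=1/(8M\zeta^2)$ gives $\PP(B_1)\leq\exp(-1/(64M^2\zeta^2))$.
\end{proof}

Let $w'$ be obtained from $w$ by adding $\zeta^4$ on $(0,u]$, and let $\kappa$ be defined by $w'$ as in Lemma \ref{lem-vt}. Put $y_i=w'(T_i)$ and
\[
X'=\sum_iy_i-\int w'=X+\zeta^4\big(|\{i\colon T_i\leq u\}|-u\big).
\]
In the notation of Lemma \ref{lem-grun}, $1-\kappa=\PP(Y>-X'\mid\Pi)$. Fix an outcome with $X\geq0$ outside $B_1\cup B_2$.

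If $T_1>u$, then $y_1\leq M$, $\|y\|\geq\zeta$, $q\geq\zeta^2/(2M^2)$ and $X'\geq-\zeta^4$. By \eqref{ineq-g2}, $1-\kappa\geq e^{-1}+c\zeta^2/(2M^2)-\zeta^3$.

If $T_1\leq u$, then $X'\geq a\zeta^4$ and
\[
\|y\|\leq\sum_{T_i\leq1}y_i+\sqrt{V_U}=X'+W+\zeta^4u-X_U+\sqrt{V_U}\leq X'+3/\zeta.
\]
By \eqref{ineq-g1}, $1-\kappa\geq e^{-1}+ca\zeta^5/4$.

In both cases $\kappa\leq1-e^{-1}-\zeta^6$. Lemma \ref{lem-vt} and Claim \ref{claim-bad} now give $\PP(X\geq0)\leq1-e^{-1}-\zeta^6/2$.
\end{proof}

\section{Proof of Proposition \ref{prop-stab}}

In this section $t=s+1$, and the constants implied by $O(\cdot)$ are absolute. We need two lemmas.

\begin{lem}\label{lem-sum}
Let $G_1,\ldots,G_t\subset\mathbb{R}^d$ be finite unions of closed polyhedra with $\gamma(G_i)\geq\Phi(H_i)$. If $\sum_iH_i>\|x\|$, then $x\in G_1+\cdots+G_t$.
\end{lem}

\begin{proof}
By Theorem \ref{thm-borell}, $\gamma(G_1+\cdots+G_{t-1})\geq\Phi(H_1+\cdots+H_{t-1})$. By the Neyman--Pearson lemma, among sets of given measure a half-space loses most under a translation. Hence $\gamma(x-G_t)\geq\Phi(H_t-\|x\|)$. These two measures add up to more than $1$, so the two sets intersect.
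\end{proof}

Let $L\geq32$, $m\geq L^4$ and $t\geq4$ be integers. Put
\[
h=m-L,\qquad\vartheta=h/m,\qquad v=\vartheta(1-\vartheta/t)\geq\tfrac12.
\]
For $L\leq j\leq m$ and $g=(g_{L+1},\ldots,g_m)\in\mathbb{R}^{m-L}$ define
\[
\varphi_j=\max\{L,\min\{j,m-j\}\}^{2/5},\qquad\Lambda_j(g)=\sum_{L<i\leq j}g_i-\frac jm\sum_{L<i\leq m}g_i.
\]
We say that $g$ {\it controls} a set $A\in\binom{[mt]}{h}$ if for all $L<j\leq m$,
\begin{align}\label{ineq-control}
|A\cap[jt]|\leq j\vartheta+\Big(1-\frac jm\Big)\big(|A\cap[Lt]|-L\vartheta\big)+\sqrt v\,\Lambda_j(g)+\varphi_j-1.
\end{align}

\begin{lem}\label{lem-couple}
Let $\omega$ contain each element of $[Lt]$ independently with probability $\vartheta/t$, and let $g$ be a standard Gaussian vector independent of $\omega$. They can be coupled with a uniformly random $A\in\binom{[mt]}{h}$ so that, with probability $1-O(L^{-1/5})$, we have $A\cap[Lt]=\omega$ and $g$ controls $A$.
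\end{lem}

\begin{proof}
Extend $\omega$ to a set $B$ containing each element of $[mt]$ independently with probability $\vartheta/t$. The variables $\xi_i=|B\cap[(i-1)t+1,it]|-\vartheta$ are independent and centred, with variance $v$ and $\EE|\xi_i|^3=O(1)$.

Partition the indices $L<i\leq m$ into the segments
\[
(\ell,2\ell]\cap(L,m/2]\quad\mbox{and}\quad(m-2\ell,m-\ell]\cap(m/2,m],\qquad\ell=L,2L,4L,\ldots,
\]
together with $(m-L,m]$, to which we assign $\ell=L$. Apply Theorem \ref{thm-sakh} on each segment, independently of the other segments and of $\omega$. This defines $g$; put $x_i=\xi_i-\sqrt v\,g_i$. By Markov's inequality, all sums of consecutive $x_i$ within a segment are at most $\ell^{2/5}/100$ in absolute value, except with probability $O(\ell^{-1/5})$. Summing geometric series, with probability $1-O(L^{-1/5})$ we have
\[
\Big|\sum_{L<i\leq j}x_i\Big|\leq\frac{\varphi_j}8\ \ (j\leq\lfloor m/2\rfloor),\qquad\Big|\sum_{j<i\leq m}x_i\Big|\leq\frac{\varphi_j}8\ \ (j\geq\lfloor m/2\rfloor).
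\]
Then the total sum is at most $(m/2)^{2/5}/4$ in absolute value. Since $\min\{j,m-j\}(m/2)^{2/5}/m\leq\varphi_j/2$, it follows that $|\Lambda_j(x)|\leq\varphi_j/4$ for all $j$.

Obtain $A$ from $B$ by adding or deleting $|h-|B||$ uniformly chosen elements, and let $D$ be the set of these elements. By symmetry $A$ is uniform, and so is $D$ given its size. Also $\EE|D|\leq\sqrt m$, so $D$ meets $[Lt]$ with probability at most $L/\sqrt m\leq1/L$. With $R(y)=|D\cap[y]|-|D|y/(mt)$ we have
\[
|A\cap[jt]|=j\vartheta+\Big(1-\frac jm\Big)(|\omega|-L\vartheta)+\Lambda_j(\xi)\pm R(jt).
\]
Given $|D|$, the sequence $R(y)/(mt-y)$ is a martingale and $R(y)$ has variance at most $|D|y/(mt)$. For $\ell\leq m$, Doob's inequality gives
\[
\EE\max\{R(y)^2\colon y\leq\min\{\ell t,mt/2\}\}\leq16\ell/\sqrt m\leq16\sqrt\ell.
\]
So $|R(y)|\leq\ell^{2/5}/4$ for all these $y$, except with probability $O(\ell^{-3/10})$. The same holds from the right end. Taking $\ell=L,2L,4L,\ldots$, we get $|R(jt)|\leq\varphi_j/2$ for all $j$ with probability $1-O(L^{-3/10})$. As $\frac34\varphi_j\leq\varphi_j-1$, \eqref{ineq-control} follows.
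\end{proof}

\begin{prop}\label{prop-core}
For every $0<\delta\leq 1$ there are $\delta''>0$ and positive integers $L,t_0$ with the following property. Let $t,h\geq t_0$ and $\lfloor n/t\rfloor=h+L$. If $\hf\subset\binom{[n]}{h}$ is initial, $\nu(\hf)<t$ and $\varrho(\hf,[n])\geq1-\frac1e-\delta''$, then $\varrho(\hf,[t,n])\leq\delta$.
\end{prop}

\begin{proof}
Let $\delta'$ be given by Proposition \ref{prop-poisson} for $\delta/4$, put $\delta''=\delta'/2$, and fix $L$ large in terms of $\delta$ and $\delta'$. Suppose that there is a sequence of counterexamples with $t,h\to\infty$. Put $m=h+L$. By \eqref{ineq-mono} we may assume $n=mt$. A uniformly random $h$-set $A$ avoids $[t-1]$ with probability at least $(1-1/t)^{t-1}\geq1/e$. Thus, for large $t$,
\begin{align}\label{ineq-counter}
\PP(A\in\hf)\geq1-e^{-1}-\delta'/2,\qquad\PP(A\in\hf,\ A\cap[t]=\emptyset)\geq\delta/3.
\end{align}

Divide $[Lt]$ into the cells $J_a=\{x\colon at/L<x\leq(a+1)t/L\}$, $0\leq a<L^2$. The {\it type} of a set is the vector $z=(z_a)$ of the sizes of its intersections with the cells. Let $G_z$ be the set of vectors $g$ that control some edge of $\hf$ of type $z$. It is a finite union of closed polyhedra. Passing to a subsequence, we may assume that $\gamma(G_z)$ tends to a limit $f(z)$ for every $z$.

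The type of $\omega$ converges in distribution to a vector of independent Poisson variables of mean $1/L$. Put $\mu=(1-2L^{-3/5})/L$. Let $z^*_0=0$, and for $1\leq a<L^2$ let $z_a^*$ be the number of points of $\Pi$ in $((a-1)\mu,a\mu]$. The law of $z^*$ is within total variation distance $O(L^{-1/10})$ of that limit. Indeed, coordinate $0$ contributes at most $1/L$. The sums of the other coordinates are Poisson variables with means $L-O(L^{2/5})$, and given the sum the two laws agree. So by Lemma \ref{lem-couple}, for every set $\hu$ of types,
\begin{align}\label{ineq-types}
\limsup\PP(A\in\hf,\ A\mbox{ has type in }\hu)\leq\EE[f(z^*);\,z^*\in\hu]+O(L^{-1/10}).
\end{align}

Choose a finite set of types with $z_0=0$ that contains $z^*$ with probability at least $1-1/L$. Let $\hz$ consist of its members with $f(z)\geq2/L$. For $z\in\hz$ put $H(z)=\Phi^{-1}(f(z)-1/L)$, and let $\eta=2L^{-1/10}$.

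\begin{claim}\label{claim-lp}
No probability distribution $\pi$ on $\hz$ satisfies
\begin{align}\label{ineq-lp}
\EE_\pi H(z)>\eta\quad\mbox{and}\quad\EE_\pi(z_1+\cdots+z_a)<\mu a\ \mbox{ for all }1\leq a<L^2.
\end{align}
\end{claim}

\begin{proof}
Otherwise, far enough along the sequence, there are $z^1,\ldots,z^t\in\hz$ whose empirical distribution satisfies \eqref{ineq-lp}, and $\gamma(G_z)\geq\Phi(H(z))$ for all $z\in\hz$.

Put $b_j=(\varphi_{j-1}-\varphi_j)/\sqrt v$ for $L<j\leq m$. Since $\varphi_L=\varphi_m=L^{2/5}$, we have
\[
\sqrt v\,\Lambda_j(b)=L^{2/5}-\varphi_j,\qquad\|b\|^2\leq4\sum_{j\geq L}\Big(\frac25j^{-3/5}\Big)^2\leq\eta^2.
\]
By Lemma \ref{lem-sum} there are $g^i\in G_{z^i}$ with $g^1+\cdots+g^t=tb$. Let $A_i\in\hf$ be an edge of type $z^i$ controlled by $g^i$. We verify the condition of Lemma \ref{lem-hall}.

No $A_i$ meets $J_0$. For $x\in J_a$ with $a\geq1$ we have $\sum_i|A_i\cap[x]|\leq t\mu a\leq x$. Moreover, the average of $|A_i\cap[Lt]|$ is at most $\mu L^2=L-2L^{2/5}\leq L\vartheta-L^{2/5}$. Averaging \eqref{ineq-control} and using the linearity of $\Lambda_j$, we obtain for $L<j\leq m$
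\[
\frac1t\sum_i|A_i\cap[jt]|\leq j\vartheta-\Big(1-\frac jm\Big)L^{2/5}+L^{2/5}-1=j-1-\frac jm(L-L^{2/5})\leq j-1.
\]
This gives the condition for $(j-1)t<x\leq jt$. Hence $\nu(\hf)\geq t$, a contradiction.
\end{proof}

By Claim \ref{claim-lp} and the separating hyperplane theorem, there are non-negative numbers $\alpha_a$ and $\sigma$, not all zero, such that
\begin{align}\label{ineq-dual}
\sum_{1\leq a<L^2}\alpha_a(z_1+\cdots+z_a-\mu a)\geq\sigma(H(z)-\eta)\quad\mbox{for all }z\in\hz.
\end{align}
Define a weight by $w(x)=\sum_{a\colon x\leq a\mu}\alpha_a$, and let $X$ be as in Proposition \ref{prop-poisson}. Then $X-\sigma Z$ is the left side of \eqref{ineq-dual} at $z=z^*$. Therefore, for $z\in\hz$,
\[
\PP(X\geq0\mid z^*=z)\geq\Phi(H(z)-\eta)\geq f(z)-1/L-\eta.
\]
So the right side of \eqref{ineq-types} is at most $\PP(X\geq0,\ z^*\in\hu)+O(L^{-1/10})$.

Take for $\hu$ first all types, and then the types with $z_0=\cdots=z_{L-1}=0$. In the second case $z^*\in\hu$ means $T_1>(L-1)\mu=1-O(L^{-3/5})$. Since $L$ is large, \eqref{ineq-counter} yields $\PP(X\geq0)>1-e^{-1}-\delta'$ and $\PP(X\geq0,\ T_1>1)\geq\delta/4$. This contradicts Proposition \ref{prop-poisson}.
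\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-stab}]
Take $\delta'',L,t_0$ from Proposition \ref{prop-core} for $\delta/20$, and put $h=\lfloor n/t\rfloor-L$. If $C_0$ is large, then $h\geq k$, both $t$ and $h$ are at least $t_0$, and $th/n$ is as close to $1$ as we wish. The family $\hf^{(h)}$ is initial, its matching number is at most $s$, and its density is at least that of $\hf$.

Suppose that $|\hf|\geq\frac34\binom nk$ or $|\hf|\geq|\he(n,k,s-1)|$. Then $\varrho(\hf^{(h)},[n])\geq1-\frac1e-\delta''$, in the second case by Theorem \ref{thm-kk}. Hence
\begin{align}\label{ineq-up}
\varrho(\hf^{(h)},[s+1,n])\leq\delta/20.
\end{align}
A proportion of at least $1/e$ of the $h$-sets avoid $[s]$. So $\varrho(\hf^{(h)},[n])\leq1-\frac{19}{20e}<\frac34$, which proves (i).

If the conclusion of (ii) fails, then $|\hf(\overline{[s]})|\geq|\he(n-s,k,\lfloor\delta s\rfloor)|$. Theorem \ref{thm-kk}, applied on $[s+1,n]$, gives $\varrho(\hf^{(h)},[s+1,n])\geq1-e^{-\delta/2}$, contradicting \eqref{ineq-up}.
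\end{proof}

By shifting, part (i) holds for arbitrary families. We use it in the following form.

\begin{cor}\label{cor-dense}
Let $\hg$ be an $\ell$-graph, $\ell\geq1$, and let $r\geq C_0+1$ and $|X|\geq r(\ell+C_0)$. If $\varrho(\hg,X)\geq\frac34$, then $X$ contains $r$ pairwise disjoint edges of $\hg$.
\end{cor}

\section{The proof of Theorem \ref{thm-main}}

In this section we pass from Proposition \ref{prop-stab} to the exact bound. First we show that deleting a random set changes densities very little. Eigenvalues of Kneser graphs were applied to Conjecture \ref{conj-emc} in \cite{FK22}, and the second part of the lemma is a simple case of the level-one inequalities for global functions in \cite{KLLM}.

\begin{lem}\label{lem-mix}
Let $1\leq a,b\leq k$, $|X|\geq2k$ and $k/(|X|-k)\leq\lambda\leq1$. Let $\hg\subset\binom Xb$ have density $\beta$, and let $E$ be a uniformly random $a$-subset of $X$. Then
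\begin{align}\label{ineq-mix1}
\EE\big(\varrho(\hg,X\setminus E)-\beta\big)^2\leq\lambda^2\beta(1-\beta).
\end{align}
If $a=b=k$ and all degrees of $\hg$ are at most $\theta\binom{|X|-1}{k-1}$, where $\theta\leq1$, then
\begin{align}\label{ineq-mix2}
\EE\big(\varrho(\hg,X\setminus E)-\beta\big)^2\leq\lambda^2\beta(3\theta^{1/3}+\lambda^2).
\end{align}
\end{lem}

\begin{proof}
Decompose the indicator function of $\hg$ as $f=\beta+f_1+f_2+\cdots$ along the eigenspaces of the Johnson scheme, with norms taken in the uniform probability measures. It is well known that averaging over the $b$-sets disjoint from $E$ keeps these components orthogonal and multiplies $\|f_i\|^2$ by
\[
\prod_{0\leq j<i}\frac{(a-j)(b-j)}{(|X|-a-j)(|X|-b-j)}\leq\lambda^{2i}.
\]
This gives \eqref{ineq-mix1}. For \eqref{ineq-mix2} it remains to show that $W=\|f_1\|^2$ is at most $3\theta^{1/3}\beta$.

Write $f_1(A)=\sum_{x\in A}c_x$ with $\sum_xc_x=0$. Put $p=k/|X|\leq\frac12$ and $p'=(1-p)|X|/(|X|-1)\geq\frac12$. If $x$ has degree $\theta_x\binom{|X|-1}{k-1}$, then $p'c_x=\theta_x-\beta$, and $W=pp'\sum_xc_x^2$. Note that $W\leq\beta\leq\theta$. Thus $|c_x|\leq2\theta$ and $p\sum_xc_x^2\leq2W$. By Hoeffding's comparison with sampling with replacement \cite[Theorem 4]{H63},
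\[
\EE f_1^4\leq p\sum_xc_x^4+3\Big(p\sum_xc_x^2\Big)^2\leq8\theta^2W+12W^2\leq20\theta W.
\]
H\"older's inequality gives $W^4=(\EE ff_1)^4\leq20\beta^3\theta W$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix a sufficiently small absolute constant $\varepsilon>0$. Take $C_0$ from Proposition \ref{prop-stab} for $\delta=\varepsilon^4$, and let $C$ be sufficiently large in terms of $\varepsilon$ and $C_0$. Suppose that $\hf$ violates \eqref{ineq-main}. By Lemma \ref{lem-reduce} we may assume that $\hf$ is initial. Since $\tau(\hf)>s$, the family $\hf_0=\hf(\overline{[s]})$ is non-empty. Put
\[
N=n-s,\quad M=\binom N{k-1},\quad Q=\binom{N-k}{k-1},\quad D=|\he(n,k,s)\setminus\hf|.
\]
Our assumption says that
\begin{align}\label{ineq-assume}
\Delta:=D-Q<|\hf_0|-1.
\end{align}

For $i\leq s$ define
\[
\hl_i=\left\{B\in\binom{[i+1,n]}{k-1}\colon B\cup\{i\}\in\hf\right\},\qquad d_i=\varrho(\hl_i,[i+1,n]).
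\]
By initiality and \eqref{ineq-mono}, $\hl_1\supset\cdots\supset\hl_s$ and $d_1\geq\cdots\geq d_s$. Proposition \ref{prop-stab}(ii) and \eqref{ineq-assume} give $M\sum_{i\leq s}(1-d_i)\leq D\leq(1+\varepsilon^4s)M$. So for $r=s-\lceil\varepsilon^3s\rceil$ we have $1-d_r\leq2\varepsilon$.

Put $\lambda=2k/n\leq2/(s+1)$. Then $(s-r+1)\lambda\leq3\varepsilon^3$, and hence $\binom{n-r}{k-1}\leq2M$. It follows that
\begin{align}\label{ineq-heavy}
\varrho(\hl_r,[j+1,n])\geq1-4\varepsilon\qquad(r\leq j\leq s).
\end{align}
Every ground set used below has at least $n-s-(s-r+1)k\geq n/2+k$ elements, so Lemma \ref{lem-mix} applies with this $\lambda$.

\begin{claim}\label{claim-extend}
Let $r\leq j\leq s$, and let $X$ be obtained from $[j+1,n]$ by deleting $s+1-j$ pairwise disjoint edges of $\hf(\overline{[j]})$. Then $\varrho(\hl_r,X)<0.9$ or $\varrho(\hl_j,X)<\varepsilon/2$.
\end{claim}

\begin{proof}
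Suppose not. We delete $j-r$ members of $\hl_j$ from $X$, one at a time. As long as $\hl_j$ has density at least $\varepsilon/4$ on the current set, \eqref{ineq-mix1} shows that it has a member there whose deletion changes the densities of $\hl_r$ and $\hl_j$ by at most $2\lambda/\sqrt\varepsilon$ each. The total change is at most $6\varepsilon^{5/2}\leq\varepsilon/4$, so all $j-r$ steps can be made.

There remain $n-r-(s+1-r)k\geq r(k-1+C)$ vertices, on which $\hl_r$ has density at least $\frac34$. By Corollary \ref{cor-dense} they contain $r$ disjoint members of $\hl_r$. Add the vertices $1,\ldots,r$ to these, and the vertices $r+1,\ldots,j$ to the deleted members of $\hl_j$. Together with the given edges we obtain $s+1$ disjoint edges of $\hf$, a contradiction.
\end{proof}

The argument now depends on the size of $d_s$.

\vspace{3pt}
{\noindent\bf Case 1.} $d_s<\varepsilon$.
\vspace{3pt}

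Let $j$ be maximal with $d_j\geq\varepsilon$, so that $r\leq j<s$. Put $u=s-j$, $\hg=\hf(\overline{[j]})$, $\alpha=\varrho(\hg,[j+1,n])$ and $\varepsilon_1=\varepsilon^{1/7}$.

\begin{claim}\label{claim-sparse}
$\alpha<\varepsilon_1(u+1)\lambda$.
\end{claim}

\begin{proof}
Suppose not. Starting from $X=[j+1,n]$, we delete $u+1$ edges of $\hg$ one at a time, keeping
\begin{align}\label{ineq-keep}
\varrho(\hg,X)\geq\alpha/2\quad\mbox{and}\quad\varrho(\hl_{j+1},X)\leq2\varepsilon.
\end{align}
At the start $\varrho(\hl_{j+1},X)\leq d_{j+1}<\varepsilon$.

Assume that \eqref{ineq-keep} holds. The largest degree in $\hg\cap\binom Xk$ is that of $\min X$, and by initiality the link of this vertex is contained in $\hl_{j+1}$. So \eqref{ineq-mix2} applies with $\theta=3\varepsilon$. Delete a uniformly random edge of $\hg\cap\binom Xk$. By \eqref{ineq-mix2}, the mean square change in the density of $\hg$ is at most $5\lambda^2\varepsilon^{1/3}$. By \eqref{ineq-mix1}, the mean square changes in the densities of $\hl_r,\hl_j,\hl_{j+1}$ add up to at most $3\lambda^2/(2\alpha)$. Hence for some edge the first change is at most $4\lambda\varepsilon^{1/6}$ and the other three are at most $2\lambda/\sqrt\alpha$. We delete such an edge.

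Over $u+1$ steps these changes add up to at most
\[
4(u+1)\lambda\varepsilon^{1/6}\leq\frac\alpha2\quad\mbox{and}\quad\frac{2(u+1)\lambda}{\sqrt\alpha}\leq2\sqrt{\frac{3\varepsilon^3}{\varepsilon_1}}\leq\frac\varepsilon2,
\]
respectively. Thus \eqref{ineq-keep} is maintained. At the end $\varrho(\hl_j,X)\geq\varepsilon/2$, and $\varrho(\hl_r,X)\geq0.9$ by \eqref{ineq-heavy}. This contradicts Claim \ref{claim-extend}.
\end{proof}

Since $\binom{n-j}k\leq2Mn/k$, Claim \ref{claim-sparse} gives $|\hg|<8\varepsilon_1uM$. On the other hand, $|\hf|\leq|\he(n,k,s)|-uM-(1-d_j)M+|\hg|$. As $\hf$ violates \eqref{ineq-main},
\begin{align}\label{ineq-case1}
(u-1)M+(M-Q+1)+(1-d_j)M<|\hg|<8\varepsilon_1uM.
\end{align}
This forces $u=1$, $1-Q/M<8\varepsilon_1$ and $1-d_{s-1}<8\varepsilon_1$.

A random $(k-1)$-subset of $[s,n]$ meets a given $k$-set with probability at most $1-Q/M$. So if $\hg$ had two disjoint edges, $\hl_{s-1}$ would have density at least $1-24\varepsilon_1\geq0.9$ on the rest of $[s,n]$. Since $\hl_r\supset\hl_{s-1}$, this is excluded by Claim \ref{claim-extend}. Thus $\nu(\hg)=1$. As $\hf$ is initial and $\hf_0\neq\emptyset$, we have $\binom{[s,s+k]}{k}\subset\hg$, so $\tau(\hg)>1$. Theorem \ref{thm-hm} now gives $|\hg|\leq M-Q+1$, contradicting \eqref{ineq-case1}.

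\vspace{3pt}
{\noindent\bf Case 2.} $d_s\geq\varepsilon$.
\vspace{3pt}

Put $X=[s+1,n]$. By \eqref{ineq-heavy} and Claim \ref{claim-extend} with $j=s$, deleting any $E\in\hf_0$ from $X$ changes the density of $\hl_r$ or of $\hl_s$ by at least $\varepsilon/2$. Such a change is at most the probability that a random $(k-1)$-subset of $X$ meets $E$. Hence
\begin{align}\label{ineq-klarge}
k^2\geq\varepsilon N/2.
\end{align}
Moreover, \eqref{ineq-mix1} and $\binom Nk\leq2M/\lambda$ give
\[
|\hf_0|\leq\frac{4\lambda^2}{\varepsilon^2}\big(2-\varrho(\hl_r,X)-\varrho(\hl_s,X)\big)\binom Nk\leq\frac{8\lambda}{\varepsilon^2}D.
\]
Combining this with \eqref{ineq-assume}, we obtain
\begin{align}\label{ineq-small}
D\leq(1+\varepsilon)Q,\qquad|\hf_0|\leq16\lambda Q/\varepsilon^2.
\end{align}

\begin{claim}\label{claim-local}
Let $E\in\hf_0$. Then at most $\Delta$ members of $\hl_s$ avoid $E$, and at most $\Delta$ members of $\he(n,k,s)\setminus\hf$ meet $E$. In particular, $\Delta\geq0$.
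\end{claim}

\begin{proof}
Put $\beta_i=1-\varrho(\hl_i,X\setminus E)$. Then $\beta_1\leq\cdots\leq\beta_s$ and $\sum_i\beta_i\leq D/Q\leq1+\varepsilon$. So $\beta_r<0.1$, and Claim \ref{claim-extend} gives $\beta_s>1-\varepsilon/2$. Consequently $\beta_{s-1}\leq2\varepsilon$.

Suppose that $B\in\hl_s$ avoids $E$. Apply Claim \ref{claim-extend} with $j=s-1$ to the edges $E$ and $B\cup\{s\}$. As $\hl_r\supset\hl_{s-1}$, it gives $\varrho(\hl_{s-1},X\setminus(E\cup B))<0.9$. So deleting $B$ from $X\setminus E$ changes the density of $\hl_{s-1}$ by at least $\frac1{20}$. These sets $B$ have density $1-\beta_s$ on $X\setminus E$, and \eqref{ineq-mix1} yields
\[
1-\beta_s\leq400\lambda^2\beta_{s-1}\leq\beta_{s-1}/2.
\]
Therefore at least $Q(\beta_s+\beta_{s-1})\geq Q+Q(1-\beta_s)$ members of $\he(n,k,s)\setminus\hf$ avoid $E$. This family has $Q+\Delta$ members in all, and both statements follow.
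\end{proof}

By \eqref{ineq-assume} we now have $|\hf_0|\geq2$. Choose $E,E'\in\hf_0$ with $d=|E'\setminus E|\geq1$ maximal. Let $B$ be a $(k-1)$-subset of $X\setminus E$ that meets $E'$. Either $B\in\hl_s$, or $B\cup\{s\}$ is a member of $\he(n,k,s)\setminus\hf$ that meets $E'$. By Claim \ref{claim-local},
\begin{align}\label{ineq-last}
Q-\binom{N-k-d}{k-1}\leq2\Delta<2|\hf_0|.
\end{align}
The left side is at least $Q(1-e^{-d\lambda/4})$, so \eqref{ineq-small} gives $d\leq256/\varepsilon^2$. By the maximality of $d$ we have $|\hf_0|\leq N^{2d}$. The left side of \eqref{ineq-last} is also at least $\binom{N-k-1}{k-2}\geq2^{k-2}$. Hence
\[
2^{k-2}<2N^{512/\varepsilon^2}.
\]
Since $N\geq C$ is large, this contradicts \eqref{ineq-klarge}. Both cases are impossible, and the theorem follows.
\end{proof}

\end{document}
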